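\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\lex}{<_{\mathrm{lex}}}
\newcommand{\lexeq}{\le_{\mathrm{lex}}}
\newcommand{\hole}{\Box}
\newcommand{\piece}{\preceq}
\newcommand{\below}{\sqsubseteq}
\newcommand{\BS}{\mathcal{B}\Sigma}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\down}{{\downarrow}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\lin}{\mathrm{lin}}

\title{Tree languages defined in first-order logic:\\ the alternation hierarchy above $\Delta_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boja\'nczyk and Segoufin characterized the forest languages definable in $\Delta_2$ by an identity of forest algebra. We extend their theorem to every level $\Delta_{n+1}$ of the quantifier alternation hierarchy. The identity keeps its shape, and its side condition becomes inseparability by $\Sigma_n$ formulas. We then prove that separation of regular forest languages is decidable for $\Sigma_2$ and for its Boolean closure $\BS_2$. It follows that definability in each of $\Sigma_2$, $\Pi_2$, $\BS_2$ and $\Delta_3$ is decidable, for the descendant order with or without the lexicographic order. We also show that the one-sided identity which was conjectured to characterize $\Sigma_2$ does not do so.
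\end{abstract}

\section{Introduction}

The \emph{membership problem} for a logic asks whether a given regular language can be defined in that logic. The \emph{separation problem} asks, given two regular languages, whether some formula of the logic is true on all of the first and false on all of the second. Membership is the case where the two languages are complements. We study both problems on finite trees, for the quantifier alternation hierarchy of first-order logic. Its levels are $\Sigma_n$ ($n$ blocks of quantifiers, the first one existential), the dual class $\Pi_n$, their intersection $\Delta_n$, and the Boolean closure $\BS_n$.

For words, first-order logic itself was characterized by Sch\"utzenberger, McNaughton and Papert~\cite{Sch,MP}, the level $\BS_1$ by I.~Simon~\cite{ISimon}, and $\Delta_2$ and $\Sigma_2$ by Arfi, Pin and Weil~\cite{Arfi,PW}. Later progress came through separation. Place and Zeitoun reduced membership for $\Sigma_{n+1}$ and $\Delta_{n+1}$ to separation for $\Sigma_n$~\cite{PZ19}; see also~\cite{ABKK}. Separation of word languages is now known to be decidable for $\Sigma_2$, $\BS_2$ and $\Sigma_3$~\cite{PZ19,PZ21,Place18}, and membership for $\BS_3$ and $\Sigma_4$~\cite{PZ26,Place18}.

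For trees, the known results stop much lower. Membership for $\BS_1$ was solved by Boja\'nczyk, Segoufin and Straubing~\cite{BSS}, and separation by piecewise testable tree languages by Goubault-Larrecq and Schmitz~\cite{GS}. Boja\'nczyk and Segoufin~\cite{BS} proved that a forest language is in $\Delta_2$, with the descendant and lexicographic orders, exactly when its syntactic forest algebra satisfies
\[
 v^\omega w v^\omega=v^\omega\qquad\text{whenever $w$ is a piece of $v$.}
\]
There are related results for ranked trees~\cite{Place08} and for two-variable logic~\cite{PS}. To our knowledge, no level above $\Delta_2$ has been shown decidable. The case of $\Sigma_2$ was left open in~\cite{BS}, with the conjecture that a one-sided form of the identity would describe it. One obstacle is that the proofs for words rely on factorization forests, and a recent analogue for forest algebras requires an additional hypothesis on the morphism~\cite{ACS}.

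This paper makes three contributions.
\begin{enumerate}
\item We characterize $\Delta_{n+1}$ by an identity, for every $n\ge1$ (Theorem~\ref{thm:main}). The case $n=1$ is the main theorem of~\cite{BS}.
\item We decide separation for $\Sigma_2$, $\Pi_2$ and $\BS_2$ (Theorem~\ref{thm:sep}). Hence membership is decidable for these classes and for $\Delta_3$. The four membership problems are also decidable without the lexicographic order (Theorem~\ref{thm:nolex}).
\item We refute the conjecture about $\Sigma_2$ (Proposition~\ref{prop:counter}).
\end{enumerate}

The identity in the first item is the one found for words in~\cite{PZ19}, but our proof is of a different kind. The identity bounds the number of disjoint places at which a local change can affect the type of a forest. We turn this bound into a formula by the route that leads from sensitivity to certificates for Boolean functions, using arguments of H.-U.~Simon~\cite{HSimon} and Nisan~\cite{Nisan} and a piercing theorem for unions of intervals~\cite{Alon}.

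For $\Sigma_2$ we combine the description of $\exists^*\forall^*$ sentences by bounded cores, due to Sankaran, Adsul and Chakraborty~\cite{SAC}, with the cost logic of Colcombet and L\"oding~\cite{CL}. For $\BS_2$ we take from~\cite{PZ19,PZ21} the use of alternating chains and of a greatest fixpoint. On words that fixpoint keeps track of finitely many subalphabets. On forests it must keep track of piece-closed languages, of which there are infinitely many. We handle them with expressions for ideals, in the manner of~\cite{GS}.

\section{Forests, algebras and templates}

We follow the notation of~\cite{BS}, and add a notion of decomposition into many parts.

\subsection{Forests and contexts}

Forests are finite, ordered, unranked, and labelled by a finite alphabet $A$. They are built from the empty forest $0$ by concatenation $s+t$ and by adding a root, $as$. The roots of a forest count as siblings. We write $x<y$ if $x$ is a proper ancestor of $y$, and $\lex$ for the lexicographic (depth-first) order. A node $x$ is \emph{left of} $y$, and $y$ is \emph{right of} $x$, if $x\lex y$ and not $x<y$. We put $T_x=\{y:x\le y\}$. A \emph{subforest} is the union of the sets $T_x$ over a nonempty run of consecutive siblings $x$. It is an interval of $\lex$. A language is \emph{commutative} if it is closed under permuting siblings.

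A \emph{context} is a forest over $A_\hole=A\cup\{\hole\}$ in which $\hole$ occurs exactly once, at a leaf called the hole. Filling the hole of $p$ with a forest $s$ or a context $q$ gives $ps$ or $pq$. An \emph{object} is a forest over $A$ or a context; these are the two \emph{sorts} of objects.

For a set $Y$ of nodes of $s$, let $s|Y$ be the forest induced on $Y$ by the labels, $<$ and $\lex$. Such a forest is a \emph{piece} of $s$, written $s|Y\piece s$. We use the theorem of Higman and Kruskal in the following form.

\begin{thm}[\cite{Higman,Kruskal}]\label{thm:kruskal}
Consider a preorder on the terms over a finite ranked alphabet, such that all operations are monotone and every term is above its subterms. Then every set of terms has a finite \emph{basis}: a finite subset such that each member of the set is above a member of the subset.
\end{thm}

This applies to forests under $\piece$. In particular, a piece-closed language is given by finitely many forbidden pieces. It is therefore defined by a universal sentence, and it is regular.

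\subsection{Forest algebras}

A forest algebra~\cite{BW} consists of a monoid $H$, written additively, and a monoid $V$ which acts faithfully on $H$ and contains the maps $g+\hole$ and $\hole+g$ for $g\in H$. Forests and contexts over $A$ form the free forest algebra. By a \emph{morphism} $\alpha$ we always mean a morphism from this algebra onto a finite one. The \emph{type} of an object is its image under $\alpha$.

A forest language is regular if and only if it is a union of sets $\alpha^{-1}(h)$ for some morphism $\alpha$, and if and only if it is definable in monadic second-order logic (MSO). The coarsest such morphism is the \emph{syntactic morphism}, and it is computable. It identifies contexts $p,q$ when, for all $r$ and $s$, the forests $rps$ and $rqs$ are both inside or both outside the language. We write $v^\omega$ for the idempotent power of $v\in V$.

\subsection{Templates and factors}\label{sec:templates}

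A \emph{template} $F$ is an object in which some nodes carry, instead of letters, pairwise distinct variables, numbered in lexicographic order. Each variable has a sort, and forest variables occur only at leaves. Substituting objects of the right sorts gives an object $F(s_1,\dots,s_m)$; the children of a context variable go into the hole of its value. A template can be evaluated on types in the same way. Its \emph{size} is its number of nodes. It is \emph{guarded} if every context variable has exactly one child, and that child is not a variable. An equivalence $\approx$ between objects of the same sort is a \emph{congruence} if $F(\bar s)\approx F(\bar t)$ whenever $s_i\approx t_i$ for all $i$.

A \emph{factor} of an object is a set of nodes, not containing the hole, of one of two kinds:
\begin{itemize}
\item a subforest, which we read as a forest;
\item a set $T_x\setminus T_y$ with $x<y$, which we read as a context with its hole at $y$.
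\end{itemize}
Every factor is nonempty and is a union of at most two intervals of $\lex$. A factor disjoint from $T_x\setminus T_y$ is either disjoint from $T_x$ or contained in $T_y$. So when we contract a factor to a single node, the factors disjoint from it remain factors. Hence any pairwise disjoint factors $s_1,\dots,s_m$ of $s$ can be contracted to variables, giving a template $F$ with $s=F(s_1,\dots,s_m)$.

\begin{lem}\label{lem:cut}
Let $X$ be a set of nodes of an object $s$, containing the hole if there is one. There are pairwise disjoint factors, all disjoint from $X$, whose contraction is a guarded template $F_X$ of size at most $8|X|+1$.
\end{lem}
\begin{proof}
Let $Z$ consist of the nodes of $X$ and their ancestors. Call a node \emph{special} if it is in $X$ or has at least two children in $Z$. The number $j$ of special nodes is at most $2|X|$. Every other node of $Z$ has exactly one child in $Z$. These other nodes form maximal paths, each running from some node $x$ to the parent of a special node $y$. For each such path take the factor $T_x\setminus T_y$. This gives at most $j$ factors.

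Next, among the roots, and among the children of each special node, consider the maximal runs of siblings outside $Z$, and take the corresponding subforests. These $j+1$ lists of siblings contain $j$ nodes of $Z$ in total, so we get at most $2j+1$ subforests. Only the special nodes remain outside the factors. The template is guarded and has at most $4j+1$ nodes.
\end{proof}

From now on, $s=F_X(s_1,\dots,s_m)$ denotes the decomposition built in this proof.

\section{Logic}

Formulas use equality, the label predicates, $<$ and $\lex$. The signature without $\lex$ is treated in Section~\ref{sec:nolex}.

The $\Sigma_{0,k}$ formulas are the quantifier-free ones. A \emph{basic} $\Sigma_{n+1,k}$ formula has the form $\exists x_1\cdots x_j\,\psi$, where $0\le j\le k$ and $\psi$ is the negation of a $\Sigma_{n,k}$ formula. A $\Sigma_{n+1,k}$ formula is a positive Boolean combination of basic ones. The class $\Sigma_n$ is the union over all $k$. This agrees with the definition by prenex forms on nonempty forests, and it keeps closure under disjunction on the empty forest. The classes $\Pi_n$ and $\BS_n$ consist of the negations and the Boolean combinations of $\Sigma_n$ formulas. A language is in $\Delta_n$ if it is in both $\Sigma_n$ and $\Pi_n$. Note that $\BS_n\subseteq\Delta_{n+1}$.

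A formula about contexts may use a constant for the hole. For $n\ge1$ this does not change what $\Sigma_n$ can define, since the hole is the only node labelled $\hole$.

\subsection{The problems}

A language $K$ \emph{separates} $L_1$ from $L_2$ if $L_1\subseteq K$ and $K\cap L_2=\emptyset$. The inputs of our algorithms are regular forest languages, in any of the usual representations. Tree languages need no separate treatment. As observed in~\cite{BS}, the set of trees is in $\Delta_2$ without $\lex$, and our classes are closed under intersection.

\subsection{Basic properties of $\Sigma_n$}

For objects of the same sort, write $s\below_{n,k}t$ if every $\Sigma_{n,k}$ sentence true in $s$ is true in $t$. The induced equivalence is $\equiv_{n,k}$. These relations get finer as $k$ grows. The following facts are standard.

\begin{lem}\label{lem:basic}
Fix $n$ and $k$.
\begin{enumerate}
\item The equivalence $\equiv_{n,k}$ has finitely many classes. A set of objects of one sort is definable in $\Sigma_{n,k}$ if and only if it is upward closed under $\below_{n,k}$. Moreover, $s\below_{n+1,k}t$ implies $t\below_{n,k}s$.
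\item If $s_i\below_{n,k}t_i$ for all $i$, then $F(\bar s)\below_{n,k}F(\bar t)$. This also holds for formulas whose free variables are assigned to non-variable nodes of $F$.
\item There is $\theta$ such that $p^i\equiv_{n,k}p^j$ for all contexts $p$ and all $i,j\ge\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Item 1 holds because there are finitely many $\Sigma_{n,k}$ sentences up to equivalence, and their negations are in $\Sigma_{n+1,k}$.

For item 2, extend the preorders to objects with parameters. Then $s\below_{n+1,k}t$ holds if and only if every tuple $\bar x$ of at most $k$ nodes of $s$ has an answer $\bar y$ in $t$ with $(t,\bar y)\below_{n,k}(s,\bar x)$. Argue by induction on $n$, answering separately inside each substituted object and copying the other nodes of $F$. In the base case, the atomic relations between nodes of different parts are determined by $F$ and by the positions of these nodes relative to the holes of their parts.

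Item 3 follows in the same way from the Ehrenfeucht--Fra\"iss\'e strategy on two long linear orders, which we use to match copies of $p$.
\end{proof}

For languages $K_i$ of the right sorts, let $F(K_1,\dots,K_m)$ be the set of all $F(\bar s)$ with $s_i\in K_i$.

\begin{lem}\label{lem:closure}
Let $n\ge2$. If $F$ is guarded and $K_1,\dots,K_m$ are in $\Sigma_n$, then so is $F(K_1,\dots,K_m)$.
\end{lem}
\begin{proof}
Treat the hole of $F$, if there is one, as a letter. As $F$ is guarded, the language is built from $\{0\}$ and the forest languages among the $K_i$ by two operations: $L+L'$, and $KaL$ where $a$ is a letter and $K$ is $\{\hole\}$ or some $K_i$.

A forest is in $KaL$ if and only if it has a node $y$ labelled $a$ such that the proper descendants of $y$ form a forest in $L$, and the other nodes, with $y$ read as the hole, form a context in $K$.

A forest is in $L+L'$ if and only if either it is in $L$ and $0\in L'$, or it has a root $x$ such that the nodes before $x$ in $\lex$ form a forest in $L$ and the other nodes form a forest in $L'$.

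Being a root is a universal property, and all the relativizations are to quantifier-free conditions. So both descriptions are in $\Sigma_n$.
\end{proof}

\section{Characterization of $\Delta_{n+1}$}\label{sec:main}

Let $\alpha$ be a morphism onto $(H,V)$ and let $v,w\in V$. We write $w\piece_n v$ if for every $k$ there are contexts $q\below_{n,k}p$ with $\alpha(q)=w$ and $\alpha(p)=v$. By Lemma~\ref{lem:basic}(1), this says that no $\Sigma_n$ sentence separates $\alpha^{-1}(w)$ from $\alpha^{-1}(v)$. Our main results are the next two theorems.

\begin{thm}[Characterization of $\Delta_{n+1}$]\label{thm:main}
Let $n\ge1$. A regular forest language is definable in $\Delta_{n+1}$ if and only if its syntactic morphism satisfies
\begin{equation}\label{eq:id}
 v^\omega w v^\omega=v^\omega\qquad\text{for }w\piece_n v.
\end{equation}
\end{thm}

\begin{thm}[Separation at level two]\label{thm:sep}
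For each of $\Sigma_2$, $\Pi_2$ and $\BS_2$, it is decidable whether one regular forest language can be separated from another by a language of that class.
\end{thm}

By Theorem~\ref{thm:kruskal}, having a piece of type $w$ is a $\Sigma_1$ property. Hence $w\piece_1v$ holds exactly when some context of type $w$ is a piece of some context of type $v$. This is the piece relation of~\cite{BS}. (The definition there allows other alphabets, but their letters can be replaced by contexts over $A$ of the same types.) So Theorem~\ref{thm:main} for $n=1$ is the theorem of Boja\'nczyk and Segoufin.

\begin{cor}\label{cor:dec}
For each of $\Sigma_2$, $\Pi_2$, $\BS_2$ and $\Delta_3$, it is decidable whether a regular forest language belongs to that class.
\end{cor}
\begin{proof}
For the first three classes, apply Theorem~\ref{thm:sep} to the language and its complement. The sets $\alpha^{-1}(v)$ with $v\in V$ are regular forest languages over $A_\hole$, so Theorem~\ref{thm:sep} also lets us compute $\piece_2$. We can then test~\eqref{eq:id} for $n=2$.
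\end{proof}

Theorem~\ref{thm:sep} is proved in Sections~\ref{sec:sigma} and~\ref{sec:bool}. The necessity of~\eqref{eq:id} follows by applying the next lemma to a language and to its complement.

\begin{lem}\label{lem:easy}
Let $L$ be in $\Sigma_{n+1}$, with syntactic morphism $\alpha$, and let $w\piece_nv$. For all $u\in V$ and $h\in H$,
\begin{equation}\label{eq:onesided}
 uv^\omega h\in\alpha(L)\quad\text{implies}\quad uv^\omega wv^\omega h\in\alpha(L).
\end{equation}
\end{lem}
\begin{proof}
For some $k$, the language $L$ is defined by a disjunction of basic $\Sigma_{n+1,k}$ sentences. By Lemma~\ref{lem:basic}, there is $\theta$ with $v^i=v^\omega$ for all $i\ge\theta$. Take contexts $q\below_{n,k}p$ of types $w$ and $v$, and take $r,s$ of types $u,h$.

The forest $rp^{2\theta+k+1}s$ is in $L$, so it satisfies one of the disjuncts $\exists\bar x\,\psi$. One of the $k+1$ middle copies of $p$ contains none of the witnesses $\bar x$. Replace that copy by $q$. Since $\neg\psi$ is in $\Sigma_{n,k}$, Lemma~\ref{lem:basic}(2) shows that $\psi(\bar x)$ still holds. The new forest is in $L$ and has type $uv^\omega wv^\omega h$.
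\end{proof}

Sufficiency comes from a statement that does not mention logic.

\begin{prop}\label{prop:bounded}
Let $\alpha$ be a morphism and $\approx$ a congruence. Assume that $\alpha(pqp)=\alpha(p)$ for all contexts $p\approx q$ such that $\alpha(p)$ is idempotent. Then there is a number $c$ such that every forest $s$ can be written as $F(s_1,\dots,s_m)$, where $F$ is guarded, has size at most $c$, and
\[
 \alpha(F(t_1,\dots,t_m))=\alpha(s)\qquad\text{whenever $t_i\approx s_i$ for all $i$.}
\]
\end{prop}

Let us first derive Theorem~\ref{thm:main}. Suppose that the syntactic morphism $\alpha$ of $L$ satisfies~\eqref{eq:id}. As $V$ is finite, there is $k$ such that $q\below_{n,k}p$ implies $\alpha(q)\piece_n\alpha(p)$. The proposition then applies to the congruence $\equiv_{n,k}$. So every $s\in L$ belongs to a language $F(K_1,\dots,K_m)\subseteq L$, where $F$ is guarded of size at most $c$ and the $K_i$ are classes of $\equiv_{n,k}$. There are finitely many such languages. Each $K_i$ is in $\BS_n\subseteq\Sigma_{n+1}$, so $L$ is in $\Sigma_{n+1}$ by Lemma~\ref{lem:closure}. The same argument applies to the complement of $L$.

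\section{Sensitivity}\label{sec:sens}

In this section we prove Proposition~\ref{prop:bounded}. Fix $\alpha$ and $\approx$ as in its statement. We first consider changes of one part of a forest, and then simultaneous changes.

\subsection{Changing one part}

Consider a forest $F(s_1,\dots,s_m)$, where $F$ is any template without a hole. Call the $i$-th variable \emph{sensitive} if the type of this forest can be changed by replacing $s_i$ alone with some $t_i\approx s_i$.

\begin{lem}\label{lem:sens}
There is a number $d$, independent of $F$ and $\bar s$, which bounds the number of sensitive variables.
\end{lem}
\begin{proof}
By Ramsey's theorem, choose $M$ such that every colouring of the pairs from $\{0,\dots,M\}$ with $|V|$ colours has a monochromatic set of size four. Put $d=2^M$. Suppose that at least $d$ variables are sensitive, and mark them.

A hole-free template with $j\ge2$ marks can be written as $PG$, where $P$ is a template with a hole and at least one mark, and $G$ has at least $j/2$ marks. To see this, take the least subforest containing all the marks. If it is a tree, its root is marked, and we let $G$ be the forest below that root. Otherwise it is a concatenation of two forests that both contain marks, and we let $G$ be one with at least half of them.

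Repeating this $M$ times gives $F=P_1\cdots P_MG$ with a mark in every $P_i$. Let $p_i$ be the context obtained from $P_i$ by substituting $\bar s$. Colour a pair $i<j$ with $\alpha(p_{i+1}\cdots p_j)$. A monochromatic set of size four yields three consecutive products of the same idempotent type $e$. Let $p$ be the middle product. It contains a marked variable. Replacing the value of that variable by an equivalent one turns $p$ into some $q\approx p$. By hypothesis $e\,\alpha(q)\,e=e=eee$, so the type of the whole forest does not change. This contradicts the sensitivity of the variable.
\end{proof}

\subsection{Changing several parts}

For a function $f$ on $\{0,1\}^m$, a coordinate is \emph{sensitive at} a point if flipping it there changes the value of $f$. It is \emph{relevant} if it is sensitive at some point. The next lemma is due to H.-U.~Simon~\cite{HSimon} for Boolean functions. His proof works for any range, and we recall it.

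\begin{lem}\label{lem:cube}
If at most $d$ coordinates are sensitive at each point, then at most $d4^d$ coordinates are relevant.
\end{lem}
\begin{proof}
Let $i$ be relevant, and let $S_i$ be the set of points at which it is sensitive. Take $x\in S_i$, and let $x'$ be its neighbour in direction $i$. At least $m-2d$ coordinates are sensitive at neither $x$ nor $x'$. Flipping one of them in $x$ gives a point of $S_i$ again.

A nonempty subgraph of the cube with minimum degree at least $\delta$ has at least $2^\delta$ vertices: split it along a coordinate that is not constant on it, and use induction. Hence $|S_i|\ge2^{m-2d}$. The lemma follows, since $\sum_i|S_i|\le d2^m$.
\end{proof}

Now fix a forest $s$. A \emph{block} is a family of at most $d$ pairwise disjoint factors of $s$ which can be replaced simultaneously, each by an equivalent object, so that the type of $s$ changes. Its \emph{support} is the union of these factors.

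\begin{lem}\label{lem:packing}
A family of blocks with pairwise disjoint supports has at most $d4^d$ members.
\end{lem}
\begin{proof}
Contract all factors of all blocks in the family, so that $s=F(s_1,\dots,s_m)$. For each block fix a replacement that changes the type. This gives an object $t_i\approx s_i$ for every $i$. For $x\in\{0,1\}^m$, let $f(x)$ be the type obtained by substituting $t_i$ where $x_i=1$ and $s_i$ where $x_i=0$. By Lemma~\ref{lem:sens} and the symmetry of $\approx$, at most $d$ coordinates are sensitive at any point. Every block contains a relevant coordinate, so Lemma~\ref{lem:cube} applies.
\end{proof}

To pass from disjoint blocks to all blocks, we use the following theorem.

\begin{thm}[Alon~\cite{Alon}]\label{thm:alon}
Consider a finite family of nonempty sets, each a union of at most $r$ closed intervals of the real line. If the family has no $\nu+1$ pairwise disjoint members, then some set of at most $2r^2\nu$ points meets every member.
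\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Place the nodes of $s$ at consecutive integers, in lexicographic order. The support of a block is then the set of integer points in a union of at most $2d$ intervals with integer endpoints. Two such unions meet only if they share an integer, and a point that lies in one of them still does after rounding down. By Lemma~\ref{lem:packing} and Theorem~\ref{thm:alon}, there is therefore a set $X$ of at most $8d^34^d$ nodes that meets the support of every block.

Take the decomposition $s=F_X(s_1,\dots,s_m)$. Its template is guarded and has size at most $c=64d^34^d+1$. Suppose that $t_i\approx s_i$ for all $i$, and that $F_X(\bar t)$ and $s$ have different types. Let $J$ be an inclusion-minimal set of indices such that replacing $s_i$ by $t_i$ for $i\in J$ changes the type. In the resulting forest, undoing any one of these replacements restores the type $\alpha(s)$. So all variables in $J$ are sensitive there, and $|J|\le d$ by Lemma~\ref{lem:sens}. (This is Nisan's argument for minimal blocks~\cite{Nisan}.) The factors $s_i$ with $i\in J$ thus form a block whose support misses $X$, a contradiction.
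\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Separation by $\Sigma_2$}\label{sec:sigma}

In this section we prove Theorem~\ref{thm:sep} for $\Sigma_2$. The case of $\Pi_2$ follows by exchanging the two inputs.

A \emph{cost formula} $\psi(N)$ is an MSO formula that may also use atoms $|X|>N$, each under an even number of negations. Here $N$ is a single numerical parameter. Note that $\psi(N+1)$ implies $\psi(N)$.

\begin{thm}[Colcombet and L\"oding~\cite{CL}]\label{thm:cost}
Given a cost sentence $\psi(N)$, one can decide whether for every $N$ some forest satisfies $\psi(N)$.
\end{thm}

In the terms of~\cite{CL}, the negation of $\psi$ is a sentence of cost monadic logic, and we are asking whether the function it defines on finite trees is unbounded. Forests are covered through the first-child, next-sibling encoding.

\subsection{Cores}

Following~\cite{SAC}, call a set $X$ of nodes of $s$ a \emph{core for $L$} if $s|Y\in L$ for every $Y\supseteq X$. Let $\Int_\ell(L)$ be the set of forests that have a core for $L$ with at most $\ell$ nodes. It is a subset of $L$. We write $\overline L$ for the complement of $L$.

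\begin{prop}\label{prop:cores}
Some $\Sigma_2$ language separates $L_1$ from $L_2$ if and only if $L_1\subseteq\Int_\ell(\overline{L_2})$ for some $\ell$.
\end{prop}

This gives the algorithm. Separation is impossible exactly when, for every $N$, some forest $s$ satisfies
\[
 s\in L_1\ \wedge\ \forall X\,\bigl(|X|>N\ \vee\ \exists Y\supseteq X\ \ s|Y\in L_2\bigr).
\]
The condition $s|Y\in L_2$ is expressed by relativizing to $Y$ an MSO definition of $L_2$ over $<$ and $\lex$. So this is a cost sentence, and Theorem~\ref{thm:cost} applies.

The proposition follows from two lemmas. The first uses the well-quasi-order argument of~\cite{SAC}.

\begin{lem}\label{lem:int}
For all $L$ and $\ell$, the language $\Int_\ell(L)$ is in $\Sigma_2$. If $L$ is commutative, the formula need not use $\lex$.
\end{lem}
\begin{proof}
Fix $j\le\ell$, and encode a $j$-tuple of nodes in the labels of a forest. By Theorem~\ref{thm:kruskal}, the set of pairs $(t,\bar y)$ with $t\notin L$ has a finite basis. The nodes $\bar x$ fail to form a core of $s$ if and only if some member of this basis is a piece of $(s,\bar x)$. This is an existential property of $\bar x$. Negate it, quantify $\bar x$ existentially, and take the disjunction over $j$.

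If we omit $\lex$ from the descriptions of the basis elements, the existential formula detects them up to a permutation of siblings. For commutative $L$, the pieces detected in this way still lie outside $L$.
\end{proof}

\begin{lem}\label{lem:witness}
For every $k$ there is $\ell$ such that every object $s$ has a set $X$ of at most $\ell$ nodes, containing the hole if there is one, with $s\below_{2,k}s|Y$ for all $Y\supseteq X$.
\end{lem}
\begin{proof}
Up to equivalence there are finitely many basic $\Sigma_{2,k}$ sentences. Put into $X$ the hole, and witnesses for each of these sentences that holds in $s$. Their universal parts are preserved in substructures.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cores}]
If the inclusion holds, then $\Int_\ell(\overline{L_2})$ is a separator in $\Sigma_2$ by Lemma~\ref{lem:int}. Conversely, if there is a separator in $\Sigma_{2,k}$, then Lemma~\ref{lem:witness} provides every $s\in L_1$ with a core for $\overline{L_2}$ of size at most $\ell$.
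\end{proof}

\subsection{The one-sided identity}

Boja\'nczyk and Segoufin conjectured, in the last section of~\cite{BS}, that $\Sigma_2$ is characterized by implication~\eqref{eq:onesided} for $w\piece_1v$. A parity language of the kind studied by Potthoff~\cite{Potthoff} shows that it is not. Let $P$ be the set of trees over one letter in which every node has zero or two children and every leaf has even depth. Roots have depth $0$.

\begin{prop}\label{prop:counter}
The regular language $L=\overline P$ satisfies~\eqref{eq:onesided} for all $w\piece_1v$, but it is not in $\Sigma_2$.
\end{prop}
\begin{proof}
Take contexts $q\piece p$, and $m\ge3$ such that $p^m$ has idempotent type. Put $t_1=p^mqp^ms$ and $t_2=p^ms$. We must show that $rt_1\in P$ implies $rt_2\in P$. This is clear if $p=\hole$, so assume $p\ne\hole$ and $rt_1\in P$.

The hole of $p$ is not a root, as otherwise $p^m$ would produce three siblings. Hence $t_1$ and $t_2$ have the same number of roots. Also, $p$ has a leaf other than the hole, as otherwise $p^m$ would produce a node with one child. Both $t_1$ and $t_2$ are subforests of $rt_1$. So in each of them, every node has zero or two children and all leaves have depths of the same parity. A leaf of the initial $p^m$ other than the hole shows that this parity is the same for $t_1$ and $t_2$. Therefore $rt_2\in P$.

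Now fix $\ell$, and let $s\in L$ be the complete binary tree whose leaves have odd depth $m>2\ell$. Let $X$ have at most $\ell$ nodes. At most $2\ell$ nodes are in $X$ or have nodes of $X$ in both child subtrees. Choose a depth $j<m$ at which there is no such node. For every node at depth $j$, delete that node together with one child subtree that misses $X$. What remains contains $X$, and is the complete binary tree with leaves at depth $m-1$. That tree is in $P$, so $X$ is not a core for $L$. By Proposition~\ref{prop:cores}, $L$ is not in $\Sigma_2$.
\end{proof}

\section{Separation by $\BS_2$}\label{sec:bool}

We now prove the remaining case of Theorem~\ref{thm:sep}. If a separator exists, it can be found by enumerating formulas. We show that if none exists, then there is a finite certificate of this fact, which can be checked by Theorem~\ref{thm:cost}.

\subsection{Expressions for piece-closed languages}

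In this subsection, forests are arbitrary forests over $A_\hole$, and $\hole$ is an ordinary letter. \emph{Expressions} are the terms over the finite ranked alphabet listed below. Each expression $E$ denotes a language $\sem E$.
\begin{itemize}
\item $\sem0=\{0\}$, $\ \sem{aE}=\sem E\cup a\sem E$, and $\sem{E+E'}=\sem E+\sem{E'}$.
\item For a set $B$ of letters, $\sem{\br_B(E)}$ is the least set that contains $\sem E$ and is closed under $+$ and under $t\mapsto bt$ for $b\in B$.
\item For a nonempty set $B$ of letters, $\sem{\lin_B(E_l,E,E_r)}$ is the least set that contains $\sem E$ and is closed under $t\mapsto bt$, $t\mapsto t_l+t$ and $t\mapsto t+t_r$, for $b\in B$, $t_l\in\sem{E_l}$ and $t_r\in\sem{E_r}$.
\end{itemize}
By induction, every $\sem E$ contains $0$ and is piece-closed. It is also effectively regular. Indeed, with $*$ denoting iterated concatenation, the last two languages are given by the grammars
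\[
 I=(\sem E\cup BI)^*\qquad\text{and}\qquad I=\sem{E_l}^*+(\sem E\cup BI)+\sem{E_r}^*,
\]
in which recursion occurs only below a letter.

Each operation is monotone for inclusion, and its result includes each of its arguments. Theorem~\ref{thm:kruskal} therefore gives the following.

\begin{lem}\label{lem:basis}
Every set of expressions has a finite basis for the preorder $\sem E\subseteq\sem{E'}$.
\end{lem}

The next lemma is a version, for the piece order, of the ideal decomposition in~\cite{GS}.

\begin{lem}\label{lem:ideals}
Every piece-closed language is a finite union of languages $\sem E$.
\end{lem}
\begin{proof}
The language is regular. Fix a morphism $\gamma$ that recognizes it. Write $L_h=\gamma^{-1}(h)$, and let $\down$ denote closure under pieces. It suffices to treat $I=\down L_h$ for each forest type $h$.

Say that $h$ is reachable from $g$ if $h=vg$ for some $v$. We use induction on this preorder. Let $S$ be the set of types mutually reachable with $h$. Call a type \emph{lower} if it is outside $S$ and $h$ is reachable from it. Every subforest of a forest with type in $S$ has a type that is in $S$ or lower. Since $t\piece pt$ for every context $p$, we have
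\begin{equation}\label{eq:scc}
 I=\down L_g\qquad\text{for every }g\in S.
\end{equation}
Define the following sets.
\begin{itemize}
\item $B$ consists of the letters $b$ such that $bg\in S$ for some $g\in S$.
\item $D_l$ consists of the forests $t$ of lower type such that $\gamma(t)+g\in S$ for some $g\in S$. The set $D_r$ is defined symmetrically.
\item $D$ consists of the forests with type in $S$ that have the form $0$, $at$ or $t+t'$, with $t,t'$ of lower type.
\end{itemize}
By~\eqref{eq:scc}, the set $I$ contains $\down D$ and is closed under
\begin{equation}\label{eq:ops}
 t\mapsto bt\ \ (b\in B),\qquad t\mapsto t_l+t\ \ (t_l\in\down D_l),\qquad t\mapsto t+t_r\ \ (t_r\in\down D_r).
\end{equation}
By the induction hypothesis, each of $\down D_l$, $\down D_r$ and $\down D$ is a finite union of languages of expressions. Let $E_l$ be the sum of the expressions for $\down D_l$, the empty sum being $0$, and define $E_r$ likewise. Let $E_1,\dots,E_j$ be the expressions for $\down D$.

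Suppose first that there are no $g,g'\in S$ with $g+g'\in S$. By induction on size, every forest with type in $S$ is obtained from a member of $D$ by the operations~\eqref{eq:ops}. Hence $I$ is the union of the languages $\sem{\lin_B(E_l,E_i,E_r)}$. If $B$ is empty, we use the expressions $\br_\emptyset(E_l)+E_i+\br_\emptyset(E_r)$ instead.

Otherwise, \eqref{eq:scc} shows that $I$ is also closed under $+$. Every forest with type in $S$ is obtained from members of $D$ by $+$ and the operations~\eqref{eq:ops}. Since $0\in I$, the sets $\down D_l$ and $\down D_r$ are included in $I$. Hence $I=\sem{\br_B(E_l+E_r+E_1+\dots+E_j)}$.
\end{proof}

We also need a cost formula which says that a forest contains large members of $\sem E$. Cost automata were applied to downward closures of tree languages in~\cite{BCCP}.

\begin{lem}\label{lem:large}
From an expression $E$ one can compute a cost sentence $\lambda_E(N)$ with the following properties.
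\begin{enumerate}
\item For every $N$ there is $u\in\sem E$ such that every forest with $u$ as a piece satisfies $\lambda_E(N)$.
\item For every $u\in\sem E$ there is $N$ such that every forest satisfying $\lambda_E(N)$ has $u$ as a piece.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the expression. A set of nodes is said to satisfy a sentence if the piece it induces does. This is expressed by relativization, and all subformulas use the same $N$. In proving property 1, we write $u_0,u_l,u_r$ for the forests given by induction for the arguments $E,E_l,E_r$. In proving property 2, the forest $u$ is built from finitely many members of the argument languages, and we take $N$ large enough for all of them. A pair $z<z'$ is \emph{$B$-full} if every letter of $B$ labels some node $y$ with $z\le y<z'$.

\emph{The cases $0$, $aE$ and $E+E'$.} The sentence $\lambda_0$ is true. The sentence $\lambda_{aE}$ says that the proper descendants of some node labelled $a$ satisfy $\lambda_E$. The sentence $\lambda_{E+E'}$ says that there are sets $Y$ and $Y'$, satisfying $\lambda_E$ and $\lambda_{E'}$, with every node of $Y$ left of every node of $Y'$. Both properties are immediate.

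\emph{The case $\br_\emptyset(E)$.} If $\sem E=\{0\}$, take the true sentence. Otherwise we may assume $u_0\ne0$. The sentence asks for a set $Z$ with $|Z|>N$ such that, for any $z\lex z'$ consecutive in $Z$, the set $\{y: z\lexeq y,\ y\text{ is left of }z'\}$ satisfies $\lambda_E$.

For property 1, take the sum of $N+1$ copies of $u_0$, and let $Z$ consist of their first nodes. For property 2, note that the sets above lie one to the left of the next. So they accommodate a sum of $j$ members of $\sem E$ once $N\ge j$.

\emph{The case $\br_B(E)$ with $B=\{b_1,\dots,b_r\}$ nonempty.} The sentence asks for a nonempty set $Z$ such that, in the forest induced on $Z$:
\begin{itemize}
\item every inner node has at least two children;
\item every pair of a parent and a child is $B$-full in the whole forest;
\item for every leaf $z$, the set $\{y\in Z:y\le z\}$ has more than $N$ elements, and the set $T_z$ of the whole forest satisfies $\lambda_E$.
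\end{itemize}
For property 1, put $u_{i+1}=b_1\cdots b_r(u_i+u_i)$ and $u=u_{N+1}$. Let $Z$ consist of the roots of all the copies of $u_1,\dots,u_{N+1}$ used to build $u$.

For property 2, let $u$ be built from members of $\sem E$ by a term of height at most $j$. We claim that $u$ is a piece of $T_z$ for every $z\in Z$ whose distance, in $Z$, to each leaf below it is at least $j$. This follows by induction on the term. A member of $\sem E$ is found at a leaf. For $bu'$, find $u'$ at a child $z'$ and use $B$-fullness of $z<z'$. For $u'+u''$, use two children. When $N\ge j$, the claim applies to a root of $Z$.

\emph{The case $\lin_B(E_l,E,E_r)$.} The sentence asks for a chain $Z$ of the order $<$, with $|Z|>N$, such that:
\begin{itemize}
\item for the deepest $z\in Z$, the set $T_z$ satisfies $\lambda_E$;
\item any $z<z'$ consecutive in $Z$ form a $B$-full pair, the nodes of $T_z$ left of $z'$ satisfy $\lambda_{E_l}$, and the nodes of $T_z$ right of $z'$ satisfy $\lambda_{E_r}$.
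\end{itemize}
For property 1, let $u_{i+1}$ be obtained from $u_l+u_i+u_r$ by adding all letters of $B$ as successive roots. Put $u=u_{N+1}$, and let $Z$ consist of the roots of $u_1,\dots,u_{N+1}$. For property 2, let $u$ be built from a member of $\sem E$ in $j\le N$ steps. Find that member at the deepest node of $Z$, and move up one node of $Z$ for each step.
\end{proof}

\subsection{Certificates}

Fix a morphism $\alpha$ that recognizes both input languages $L_1$ and $L_2$. Two types $g,h$ of the same sort are \emph{inseparable} if for every $k$ there are objects $s\equiv_{2,k}t$ of types $g$ and $h$. The $\BS_2$ languages are the unions of classes of some $\equiv_{2,k}$, and there are finitely many types. Hence no $\BS_2$ language separates $L_1$ from $L_2$ if and only if some $g\in\alpha(L_1)$ and $h\in\alpha(L_2)$ are inseparable.

A \emph{triple} $(E,g,h)$ consists of an expression and two types of the same sort. Let $\mathcal C$ be a finite set of triples. An object $s$ is an \emph{$N$-witness} for $(E,g,h)$ over $\mathcal C$ if $s\in\sem E$, $\alpha(s)=g$, and the following holds.
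\begin{quote}
For every set $X$ of at most $N$ nodes, containing the hole if there is one, consider the decomposition $s=F_X(s_1,\dots,s_m)$. There are triples $(E_i,g_i,h_i)\in\mathcal C$, of the sorts of the $s_i$, such that each $s_i$ satisfies $\lambda_{E_i}(N)$, and
\[
 F_X(g_1,\dots,g_m)=g,\qquad F_X(h_1,\dots,h_m)=h.
\]
\end{quote}
The type $g_i$ need not be the type of $s_i$. We call $\mathcal C$ a \emph{certificate} if it is closed under $(E,g,h)\mapsto(E,h,g)$, and each of its triples has an $N$-witness over $\mathcal C$ for every $N$.

\begin{lem}\label{lem:check}
It is decidable whether a finite set of triples is a certificate.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:cost}, it suffices to express ``$s$ is an $N$-witness for $(E,g,h)$'' by a cost sentence over $A_\hole$. The conditions $s\in\sem E$ and $\alpha(s)=g$ are effectively regular. The remaining condition has the form $\forall X\,(|X|>N\vee\psi)$, where $X$ ranges over the sets containing the hole, if there is one.

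The special nodes and the factors in Lemma~\ref{lem:cut} are MSO definable from $X$. Represent each factor by its lexicographically first node. Up to labels, $F_X$ is the piece induced by the special nodes and these representatives. The formula $\psi$ guesses a colouring of the representatives by triples of the right sorts. The two equations are regular properties of the coloured piece. Finally, $\psi$ says that each factor satisfies the sentence $\lambda_{E_i}(N)$ named by its colour. For a factor $T_x\setminus T_y$, we add the node $y$ and read its label as $\hole$. All atoms involving $N$ occur positively.
\end{proof}

\begin{prop}\label{prop:cert}
Types $g,h$ are inseparable if and only if some certificate contains a triple of the form $(E,g,h)$.
\end{prop}

This proposition finishes the proof of Theorem~\ref{thm:sep}. We run two enumerations in parallel. The first goes through the $\BS_2$ sentences and tests, with automata, whether they separate $L_1$ from $L_2$. The second looks for a certificate containing a triple $(E,g,h)$ with $g\in\alpha(L_1)$ and $h\in\alpha(L_2)$. Exactly one of them succeeds.

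The two implications of the proposition are proved in the next two subsections.

\subsection{From a certificate to inseparability}

Let $\mathcal C$ be a certificate, and fix $k$. A \emph{chain} for a triple $(E,g,h)$ is a sequence of objects
\[
 t^1\below_{2,k}t^2\below_{2,k}\dots\below_{2,k}t^j
\]
such that $t^1\in\sem E$ and the types alternate $g,h,g,\dots$. We show by induction on $j$ that every triple of $\mathcal C$ has a chain of length $j$. This suffices: when $j$ exceeds the number of classes of $\equiv_{2,k}$, two consecutive members of the chain are equivalent.

For $j=1$, take any witness. For the induction step, fix a chain of length $j$ for each of the finitely many triples. Let $\ell$ be given by Lemma~\ref{lem:witness}. By Lemma~\ref{lem:large}(2), we can choose $N\ge\ell$ such that, for each triple $(E',g',h')\in\mathcal C$, the first member of its chain is a piece of every forest satisfying $\lambda_{E'}(N)$.

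Let $s$ be an $N$-witness for $(E,g,h)\in\mathcal C$, and let $X$ be the set given for $s$ by Lemma~\ref{lem:witness}. Write $s=F_X(s_1,\dots,s_m)$, and take triples $(E_i,g_i,h_i)$ as in the definition of a witness. Let $t_i^1,\dots,t_i^j$ be the chain fixed for the reversed triple $(E_i,h_i,g_i)$, and put
\[
 t^r=F_X(t_1^r,\dots,t_m^r)\qquad(1\le r\le j).
\]
These objects have types $h,g,h,\dots$, and they increase for $\below_{2,k}$ by Lemma~\ref{lem:basic}(2). By the choice of $N$ we have $t_i^1\piece s_i$ for all $i$. When $s_i$ is a context, this embedding maps the hole to the hole, since it preserves labels. So $t^1$ is of the form $s|Y$ with $Y\supseteq X$, and therefore $s\below_{2,k}t^1$. Thus $s,t^1,\dots,t^j$ is a chain of length $j+1$ for $(E,g,h)$.

\subsection{From inseparability to a certificate}

Call a triple $(E,g,h)$ \emph{realized} if for every $k$ there are objects $s,t\in\sem E$ of types $g,h$ with $s\equiv_{2,k}t$. This notion is symmetric in $g$ and $h$. For each unordered pair $\{g,h\}$, use Lemma~\ref{lem:basis} to choose a finite basis of the set of expressions $E$ such that $(E,g,h)$ is realized. Let $\mathcal C$ consist of the resulting triples, in both orders. We show that $\mathcal C$ is a certificate and that it contains a triple for every inseparable pair.

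Fix $N$. For each expression $E$ occurring in $\mathcal C$, let $u_E\in\sem E$ be given by Lemma~\ref{lem:large}(1).

\begin{lem}\label{lem:k1}
For all large enough $k$, if $s\equiv_{2,k}t$, then $\mathcal C$ contains a triple $(E,\alpha(s),\alpha(t))$ with $u_E\piece s$.
\end{lem}
\begin{proof}
Otherwise there are counterexamples $s,t$ for arbitrarily large $k$, and we may assume that they always have the same types $g,h$. Let $D$ be the set of forests over $A_\hole$ that have no piece $u_E$ with $(E,g,h)\in\mathcal C$. It is piece-closed, and it contains the first object of each counterexample. By Lemma~\ref{lem:ideals}, a single language $\sem{E'}\subseteq D$ contains these objects for arbitrarily large $k$.

The language $\sem{E'}$ is defined by a universal sentence. So for large $k$ it contains $t$ whenever it contains $s$. Hence $(E',g,h)$ is realized, and $\sem E\subseteq\sem{E'}$ for some $(E,g,h)\in\mathcal C$. This gives $u_E\in D$, which contradicts the definition of $D$.
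\end{proof}

In particular, $\mathcal C$ contains a triple for every inseparable pair. Fix $k$ as in the lemma, and at least as large as the number of nodes of every $u_E$.

\begin{lem}\label{lem:k2}
There is $k'$ with the following property. Let $s\equiv_{2,k'}t$ and $s=F(\bar s)$, where $F$ is guarded and has size at most $8N+1$. Then there are decompositions $s=F(\bar s')$ and $t=F(\bar t')$ such that $s_i\below_{2,k}s_i'$ and $s_i'\equiv_{2,k}t_i'$ for all $i$.
\end{lem}
\begin{proof}
There are finitely many languages $F(K_1,\dots,K_m)$ in which $F$ is as above and each $K_i$ is upward closed under $\below_{2,k}$. By Lemma~\ref{lem:closure}, they are all in $\Sigma_{2,k'}$ for some $k'$. Compare tuples componentwise by $\below_{2,k}$. Then each decomposition along $F$ of one of $s,t$ lies below some decomposition along $F$ of the other.

Choose a decomposition $\bar s'$ of $s$, above $\bar s$, whose tuple of classes is maximal. Above it there is a decomposition $\bar t'$ of $t$, and above that a decomposition $\bar s''$ of $s$. By maximality, these three tuples are componentwise equivalent.
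\end{proof}

Now let $(E,g,h)\in\mathcal C$. As it is realized, there are $s,t\in\sem E$ of types $g,h$ with $s\equiv_{2,k'}t$. We claim that $s$ is an $N$-witness. Given $X$, apply Lemma~\ref{lem:k2} to $s=F_X(\bar s)$, and put $g_i=\alpha(s_i')$ and $h_i=\alpha(t_i')$. Then $F_X(\bar g)=g$ and $F_X(\bar h)=h$.

By Lemma~\ref{lem:k1}, there are triples $(E_i,g_i,h_i)\in\mathcal C$ with $u_{E_i}\piece s_i'$. From $s_i\below_{2,k}s_i'$ we get $s_i'\below_{1,k}s_i$. Since $u_{E_i}$ has at most $k$ nodes, it is also a piece of $s_i$. Hence $s_i$ satisfies $\lambda_{E_i}(N)$, which proves the claim. The set $\mathcal C$ does not depend on $N$, so it is a certificate. This ends the proof of Proposition~\ref{prop:cert}.

\section{The descendant order alone}\label{sec:nolex}

We now remove $\lex$ from the signature. We write $\Sigma_n(<)$, and so on, for the resulting classes, and $\piece_n^<$ for the corresponding relation on context types. Every language definable in this signature is commutative. Commutativity is decidable, since it amounts to the identity $g+h=h+g$ in the syntactic algebra.

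\begin{thm}\label{thm:nolex}
Let $L$ be a regular forest language.
\begin{enumerate}
\item For $n\ge2$, $L$ is in $\Delta_{n+1}(<)$ if and only if it is commutative and its syntactic morphism satisfies $v^\omega wv^\omega=v^\omega$ for $w\piece_n^<v$.
\item Let $\mathcal F$ be one of $\Sigma_2$, $\Pi_2$, $\BS_2$ and $\Delta_3$. Then $L$ is in $\mathcal F(<)$ if and only if it is commutative and in $\mathcal F$. In particular, membership in $\mathcal F(<)$ is decidable.
\end{enumerate}
\end{thm}

The case of $\Delta_2(<)$ is in~\cite{BS}. Item 2 cannot be extended to $\Sigma_3$. As explained in~\cite{BS}, a construction of Potthoff gives a commutative $\Sigma_3$ language that is not first-order definable without $\lex$.

Lemmas~\ref{lem:basic} and~\ref{lem:easy} hold in the smaller signature, with the same proofs. The part of Lemma~\ref{lem:closure} about $L+L'$ needs a replacement.

\begin{lem}\label{lem:oplus}
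Let $n\ge2$. If $L_1$ and $L_2$ are in $\Sigma_{n+1}(<)$, then so is the commutative closure of $L_1+L_2$.
\end{lem}
\begin{proof}
In this proof the preorders refer to the signature without $\lex$. Let both languages be in $\Sigma_{n+1,k}(<)$. Choose $\theta\ge k$ such that $\theta$ copies of any tree are $\equiv_{n+1,k}$-equivalent to $\theta+1$ copies. For trees $u,u'$ we have
\begin{equation}\label{eq:absorb}
 u'\below_{n,k}u\quad\text{implies}\quad\theta\cdot u\below_{n+1,k}\theta\cdot u+u'.
\end{equation}
Indeed, a basic sentence true in $\theta\cdot u$ is true in $(\theta+1)\cdot u$. Its witnesses miss one copy of $u$, and that copy can be replaced by $u'$.

Choose a representative $u$ for each $\equiv_{n+1,k}$-class of trees. Given $s_1\in L_1$ and $s_2\in L_2$, let $m_{i,u}$ be the number of trees of $s_i$ in the class of $u$, truncated at $\theta$. Then $s_i\equiv_{n+1,k}\sum_um_{i,u}\cdot u$. Let $\chi$ say that one can choose distinct roots, $m_{i,u}$ of them for each pair $(i,u)$, so that:
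\begin{itemize}
\item the tree $t$ at a root chosen for $(i,u)$ satisfies $u\below_{n+1,k}t$;
\item the tree $t$ at any other root satisfies $t\below_{n,k}u$ for some $(i,u)$ with $m_{i,u}=\theta$.
\end{itemize}
The second condition is in $\Pi_n(<)$, because not being a root is an existential property and $n\ge2$. So $\chi$ is in $\Sigma_{n+1}(<)$. It holds in $s_1+s_2$.

In any model of $\chi$, assign each tree to a side $i$ as the two conditions indicate. By~\eqref{eq:absorb} and Lemma~\ref{lem:basic}(2), the trees on side $i$ form a forest $t_i$ with $s_i\below_{n+1,k}t_i$, so $t_i\in L_i$. The model is thus in the commutative closure of $L_1+L_2$. There are finitely many sentences $\chi$, and their disjunction defines this closure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nolex}]
In item 1, necessity follows from Lemma~\ref{lem:easy}. For sufficiency, apply Proposition~\ref{prop:bounded} as in Section~\ref{sec:main}, with the congruence of the smaller signature. It expresses $L$ as a finite union of languages $F(K_1,\dots,K_m)$, with $F$ guarded and each $K_i$ in $\BS_n(<)$. Since $L$ is commutative, we may replace these languages by their commutative closures. The closures are in $\Sigma_{n+1}(<)$, by induction on $F$. For sums we use Lemma~\ref{lem:oplus}. For $KaL'$ with $K$ commutative, the closure is $KaL''$, where $L''$ is the closure of $L'$, and the formula from Lemma~\ref{lem:closure} does not introduce $\lex$. The complement of $L$ is treated in the same way.

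For item 2, let $L$ be commutative and in $\mathcal F$. We must show that it is in $\mathcal F(<)$.

\emph{The classes $\Sigma_2$ and $\Pi_2$.} By Proposition~\ref{prop:cores} and Lemma~\ref{lem:int}, if one commutative language is separated from another in $\Sigma_2$, then it is also separated from it in $\Sigma_2(<)$. Apply this to $L$ and $\overline L$, in the appropriate order.

\emph{The class $\Delta_3$.} For the syntactic morphism $\alpha$ of $L$, the sets $\alpha^{-1}(v)$ are commutative languages over $A_\hole$. By the previous paragraph, $\piece_2$ and $\piece_2^<$ coincide. Now combine Theorem~\ref{thm:main} with item 1.

\emph{The class $\BS_2$.} Let $L$ be a union of classes of $\equiv_{2,k}$, in the full signature, and take $\ell$ from Lemma~\ref{lem:witness}. Let $\Cl(K)$ be the complement of $\Int_\ell(\overline K)$. It contains $K$, and it is in $\Pi_2(<)$ when $K$ is commutative. By Lemma~\ref{lem:witness}, every $s\in\Cl(K)$ satisfies $s\below_{2,k}t$ for some $t\in K$.

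Put $L_j=L$ for even $j$ and $L_j=\overline L$ for odd $j$. Let $C_0$ be the set of all forests, and let
\[
 C_{j+1}=C_j\cap\Cl(C_j\cap L_j).
\]
By induction, every $C_j$ is in $\Pi_2(<)$. If $C_j$ is nonempty, we obtain forests $t_{j-1}\below_{2,k}\dots\below_{2,k}t_0$ with $t_i\in C_i\cap L_i$. Consecutive members of this sequence are not equivalent, so its length is bounded. Hence $C_j$ is empty for large $j$. A forest in $C_j\setminus C_{j+1}$ lies outside $L_j$. Therefore $L$ is the finite union of the sets $C_j\setminus C_{j+1}$ with $j$ odd, and it is in $\BS_2(<)$.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} holds at every level, but it gives an algorithm for $\Delta_{n+1}$ only when $\piece_n$ can be computed. We can do this for $n\le2$. Separation for $\Sigma_3$ on forests would settle $\Delta_4$, and we leave it open. We also leave open membership for $\Sigma_3$. On words it follows from separation for $\Sigma_2$ through a one-sided identity. Proposition~\ref{prop:counter} shows that on forests this method already fails one level lower. The argument of Section~\ref{sec:sens} needs both directions of the identity, because it applies Lemma~\ref{lem:sens} to modified forests, which may lie on either side of the language.

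We have not determined the complexity of these problems. In particular, our procedure for $\BS_2$ comes with no explicit bound on the size of a certificate. Finally, we have not treated the signatures with child, next sibling or closest common ancestor, about which~\cite{BS} also asks. Proposition~\ref{prop:bounded} may be of use there, since it applies to an arbitrary congruence.

\end{document}
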